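# Finite-time blow-up for the Serre–Green–Naghdi equations from smooth data with positive depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the classical Serre–Green–Naghdi equations are not globally well posed for smooth data. There are smooth, compactly supported perturbations of still water, with strictly positive depth, whose solutions develop a dry point and an unbounded velocity gradient in finite time. The bottom is flat, and there is no forcing or surface tension. The initial surface can lie nowhere below the rest level. Alternatively, the energy and the lifespan can both be arbitrarily small.

## 1. Introduction

The one-dimensional Serre–Green–Naghdi (SGN) equations for the depth $h$ and the averaged velocity $u$ are

$$h_t+(hu)_x=0,\qquad u_t+uu_x+gh_x+\frac1{3h}\big(h^2\ddot h\big)_x=0, \tag{1.1}$$

where a dot denotes $\partial_t+u\partial_x$. If the depth at infinity is $h_\infty$, they conserve the energy

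$$\mathcal H=\frac12\int\Big(hu^2+\tfrac13h^3u_x^2+g(h-h_\infty)^2\Big)\,dx .$$

### Previous results

If $(h_0-h_\infty,u_0)\in H^s\times H^{s+1}$ with $s>3/2$ and $\inf h_0>0$, there is a unique maximal solution that is continuous in this space and has positive depth. See Li [12] and Israwi [11].

The justifications of (1.1) as a model of water waves [12], and of its hyperbolic relaxations, apply while this solution stays regular. In particular, Duchêne [5] proved that regular solutions are limits of solutions of the Favrie–Gavrilyuk system. See [6] for further developments.

Whether regular solutions exist for all time has remained open. Duchêne and Klein [7] raise this question and test several scenarios numerically, including nearly dry data. The question is recalled in [13]. The closest results are the following.

- Bae and Granero-Belinchón [3] proved that certain solutions whose depth *already vanishes initially* cannot remain smooth, assuming that they exist. Such data lie outside the well-posedness theory.
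- Guelmame [9] proved blow-up for SGN *with surface tension* and for a modified SGN system. The proof uses an energy that controls $\|h_x\|_{L^2}$, which $\mathcal H$ does not. With surface tension, small energy keeps the depth away from zero, and global weak solutions exist [10].

### The result

**Theorem.** *Let $g,h_\infty>0$. There are data with $h_0-h_\infty,\ u_0\in C_c^\infty(\mathbb R)$ and $\min h_0>0$ for which the solution of (1.1) has a finite maximal time of existence $T$. It satisfies $(h-h_\infty,u)\in C^\infty([0,T);H^s)$ for every $s$. Both $h$ and $u$ are bounded on $\mathbb R\times[0,T)$. At $x=0$,*

$$0<h\le C(T-t)^2,\qquad \limsup_{t\uparrow T}\,(T-t)u_x=+\infty,\qquad \liminf_{t\uparrow T}\,(T-t)u_x=-\infty. \tag{1.2}$$

*The data can be chosen to have either one of the following properties.*

*(a) $h_0\ge h_\infty$ everywhere.*

*(b) For a prescribed $\kappa>0$: $h_0\le h_\infty$, the perturbation is supported in $[-\kappa,\kappa]$, $\mathcal H<\kappa$, and $T<\kappa$.*

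*There are also smooth periodic solutions, with positive initial depth, that satisfy (1.2).*

The periodic solutions also solve the two-dimensional equations on $\mathbb T^2$, so global regularity fails there too. The construction follows an unstable trajectory and lies outside the shallow-water regime. We make no claim about generic data, or about data that are small in a high Sobolev norm.

### The mechanism

In Lagrangian variables, the top of each fluid column moves like a ball under gravity with a repulsive force $p/h^2$, where $p$ is the pressure. We arrange a sequence of light *cores*, separated by heavy *walls*, that accumulates at the origin.

The walls are thrown upwards and do not come down before the blow-up time. Core $n$ lands at time $T-2^{-n}$. It pushes the adjacent wall outwards and spreads into a film. This creates a short pressure pulse, which makes the columns nearest the origin bounce. The bounces in turn launch later cores and walls.

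The $n$-th bounce amplifies perturbations by a factor of order $\log n$. The product of these factors grows faster than any power of $2^n$. This allows the whole structure to be encoded in $C^\infty$ data.

To construct it, we prescribe a truncated pressure, solve a boundary value problem in time for each column, and recompute the pressure. Schauder's theorem gives a fixed point (Section 4). We then show that the truncation is inactive (Sections 5–7) and that the data are smooth (Section 8).

Mass coordinates and the elliptic equation for the pressure are known; see [8]. The principle that each scale amplifies smaller ones appears in the work of Córdoba, Martínez-Zoroa and Zheng [4], and in recent constructions for the Euler equations [1, 14]. Our treatment of the bounces is in the spirit of the anti-integrable limit [2].

## 2. Setting

### Lagrangian form

Multiply $x$ by $\sqrt3$ and $t$ by $\sqrt{3g}/2$, and rescale $u$ accordingly. The momentum equation becomes $h\dot u+p_x=0$, with $p=h^2(2+\ddot h)$.

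From now on we use the variables $(q,t)$, where $dq=h\,dx-hu\,dt$. Put $v=1/h$ and $w=h_t$. Then $v_t=u_q$ and $u_t=-p_q$. Eliminating $u$ gives

$$h_{tt}=pv^2-2, \tag{2.1}$$

$$Lp:=-p_{qq}+v^4p=f:=2v^2+2w^2v^3. \tag{2.2}$$

Conversely, (2.1)–(2.2) imply $v_{tt}=-p_{qq}$. A smooth solution that is even in $q$ therefore gives a solution of SGN through

$$x=\int_0^q v\,dq',\qquad u=x_t,\qquad u_x=-w/h. \tag{2.3}$$

We work on $q\ge0$ with $p_q(0,t)=0$. When $h,v,w$ are bounded, (2.2) has a unique bounded solution. It is positive and belongs to $W^{2,\infty}$, and $L$ satisfies the maximum principle.

### Scales

The blow-up time will be $t=0$. For large $n$ set

$$\tau_n=2^{-n},\qquad k_n=\lfloor\log_2\log n\rfloor,\qquad \varepsilon_n=2^{-k_n},$$

$$t_n=-\tau_n,\qquad s_n=-\tfrac32\tau_n,\qquad J_n=[s_n,s_{n+1}),\qquad r_n=\frac{t-t_n}{\tau_n\varepsilon_n^4},$$

$$M_n=\tau_n^3,\qquad \delta_n=\tau_n^5\varepsilon_n^8,\qquad \Pi_n=\tau_n^4\varepsilon_n^{-2},\qquad q_n=M_n/7.$$

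Write $\langle r\rangle=1+|r|$. Since $\varepsilon_n\asymp1/\log n$, for fixed $C,c>0$ we have

$$\exp(\varepsilon_n^{-C})\le\tau_n^{-c}\quad\text{for large }n. \tag{2.4}$$

The initial time is $s_N$, with $N$ large. For $m\ge N$, *cell $m$* is the interval $[q_m,q_{m-1})$, of length $M_m$. It consists of the core $\mathsf C_m=[q_m,q_m+\delta_m]$ and the wall $\mathsf W_m=(q_m+\delta_m,q_{m-1})$. The points of $\mathsf W_m$ within $\tau_m^{20}$ of either end form its two *layers*. The rest is its *bulk*.

The wall and the core will stop bouncing at the times $s_{a(m)}$ and $s_{b(m)}$, where

$$a(m)=\lfloor m/4\rfloor,\qquad b(m)=m+1-2k_m .$$

Thus $\tau_{a(m)}\asymp\tau_m^{1/4}$ and $2\tau_{b(m)}=\tau_m\varepsilon_m^{-2}$. Put $N_0=a(N)-1$.

An absolute constant $K\ge1$ will be fixed in Section 7, and $N$ is large in terms of $K$. Through Section 7, the constants $C$ and those in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $K$. They do not depend on $N$, on the indices, or on the exterior profile defined next.

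### The exterior

Let $q_*=q_{N-1}$, $d=\tau_N^2\varepsilon_N^6$ and $y=(q-q_*)/d^2$. On $q\ge q_*$ fix smooth functions $\bar h\ge\hat h\ge d$, equal to $d$ for $y\le1$ and constant for large $q$. Put

$$\omega=(\hat h/d)^{1/4},\qquad \Psi=\omega\hat h^2 .$$

We assume that near each point one of the following holds:

- **(E1)** $\bar h=\hat h$ and $|(\bar h^2)_q|+\bar h^2|(\bar h^2)_{qq}|\le\tau_N$;
- **(E2)** $\hat h$ is constant and $\bar h^2+\bar h^4|(\bar h^2)_{qq}|\le\tau_N\Psi$.

Except for part (b) of the theorem, we only need $\bar h=\hat h\equiv d$.

## 3. Bouncing trajectories

Let $I=[-\frac12,\frac14]$. Let $\mathcal N_\varepsilon\subset L^1(I)$ be the open convex set defined by

$$\int\nu>\frac1{5K},\qquad \int|\nu|<5K,\qquad \int_{|\sigma|>\varepsilon^2}|\nu|<5K\varepsilon .$$

**Lemma 1 (one bounce).** *For small $\varepsilon$ there is a smooth map $(A,B,\nu)\mapsto H$ from $[\frac18,2]^2\times\mathcal N_\varepsilon$ to $C^1(I)$ such that*

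$$H''=\varepsilon^2\nu H^{-2}-2,\qquad H(-\tfrac12)=A,\qquad H(\tfrac14)=B/4,\qquad H\asymp\varepsilon+|\sigma| .$$

*This map and its derivatives of each order are bounded uniformly in $\varepsilon$. Moreover,*

$$H'(-\tfrac12)=\tfrac12-2A+e_-,\qquad H'(\tfrac14)=B-\tfrac14+e_+,$$

*where $e_\pm$ and their derivatives of each order are $O(\varepsilon)$.*

*Proof.* Let $H_0=|\sigma|(2A+\frac12-|\sigma|)$ for $\sigma\le0$, and $H_0=\sigma(B+\frac14-\sigma)$ for $\sigma\ge0$. Let $\varphi$ be affine on each side of $0$, equal to $1$ at $0$ and to $0$ on $\partial I$. Let $G$ be the Dirichlet Green function of $-\partial_\sigma^2$ on $I\setminus\{0\}$. It satisfies $0\le G(\sigma,\sigma')\le|\sigma'|$.

Put $\eta_0=1/(10\sqrt K)$. We seek $H=\varepsilon Y$, where

$$Y=H_0/\varepsilon+\eta\varphi-z,\qquad \eta\in[\eta_0,\eta_0^{-1}],\qquad \|z\|_{C(I)}\le\eta_0/4 .$$

In this range $Y\asymp1+|\sigma|/\varepsilon$. The differential equation away from $0$, and the continuity of $H'$ at $0$, follow from

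$$z=\varepsilon^{-1}\int G(\cdot,\sigma')\,Y^{-2}\nu\,d\sigma',\qquad \int\varphi Y^{-2}\nu=2A+B+\tfrac34-6\varepsilon\eta. \tag{3.1}$$

The function $Y^{-2}$ and its derivatives of each order in $(z,\eta,A,B)$ are $O(\zeta)$, where $\zeta=(1+|\sigma|/\varepsilon)^{-2}$. We have $\varepsilon^{-1}|\sigma|\zeta\le1$ on $I$, and $\varepsilon^{-1}|\sigma|\zeta\le\varepsilon$ for $|\sigma|\le\varepsilon^2$.

Hence the right side of the first equation in (3.1) is $O(\varepsilon)$, as are its derivatives in $(z,\eta,A,B)$. Its derivatives involving $\nu$ are $O(1)$. The contraction principle gives a smooth solution $z(\eta,A,B,\nu)$ with bounded derivatives, and $z,\partial_\eta z=O(\varepsilon)$.

For $|\sigma|\le\varepsilon^2$ we now have $Y=\eta+O(\varepsilon)$ and $\partial_\eta Y=1+O(\varepsilon)$. The second equation therefore reads

$$\eta^{-2}\int\nu=2A+B+\tfrac34+O(\varepsilon),$$

and the $\eta$-derivative of the error is also $O(\varepsilon)$. It has a unique root in $(\eta_0,\eta_0^{-1})$, which is uniformly nondegenerate. The implicit function theorem bounds all derivatives of $\eta$ and $z$. The identity $H''=Y^{-2}\nu-2$ then gives the bounds in $C^1(I)$.

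Finally,

$$e_-=2\varepsilon\eta-2\int_{\sigma<0}|\sigma|Y^{-2}\nu,\qquad e_+=-4\varepsilon\eta+4\int_{\sigma>0}\sigma Y^{-2}\nu ,$$

and $|\sigma|\zeta\le\varepsilon$. ∎

We next join bounces together. Let $j>N_0$, and suppose that a function $p(t)$ satisfies

$$K^{-1}\Pi_i\langle r_i\rangle^{-5}\le p\le K\Pi_i\langle r_i\rangle^{-3/2}\quad\text{on }J_i \tag{3.2}$$

for $N_0\le i<j$. Note that (3.2) implies

$$\int_{J_i}p\,dt\lesssim\tau_i^5\varepsilon_i^2. \tag{3.3}$$

It also implies that $\nu_i(\sigma)=\tau_i^{-4}\varepsilon_i^{-2}p(t_i+\tau_i\sigma)$ belongs to $\mathcal N_{\varepsilon_i}$.

Given $A_i\in[\frac18,2]$, define $h(t_i+\tau_i\sigma)=\tau_i^2H(\sigma)$ on $J_i$, using Lemma 1 with the parameters $(A_i,A_{i+1},\nu_i)$. Then $h$ is continuous, solves (2.1) on each $J_i$, and has $h(s_i)=A_i\tau_i^2$. The velocities match at $s_i$ exactly when

$$A_i=\tfrac14+E_i(A_{i-1},A_i,A_{i+1},\nu_{i-1},\nu_i),\qquad E_i=\tfrac14e_-^{(i)}-\tfrac12e_+^{(i-1)}. \tag{3.4}$$

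The function $E_i$ and its derivatives of each order are $O(\varepsilon_i)$.

Prescribe $A_{N_0}=\frac14$ and $A_j=\alpha\in[\frac18,2]$. The system (3.4) for $N_0<i<j$ is a contraction in the maximum norm. Its unique solution depends smoothly on $\alpha$ and the $\nu_i$, with a Lipschitz constant in the maximum norm independent of $j$. We call the resulting trajectory the *chain with final data $(j,\alpha)$*. By uniqueness, its restriction to $t\le s_{j'}$, for $N_0<j'<j$, is the chain with final data $(j',A_{j'})$.

On $J_i$, for $i<j$, a chain satisfies

$$h\asymp\tau_i^2\varepsilon_i+\tau_i|t-t_i|,\qquad |w|\lesssim\tau_i. \tag{3.5}$$

At its final time,

$$h(s_j)=\Gamma(s_j),\qquad w(s_j)=\Gamma'(s_j)+O(\varepsilon_j\tau_j), \tag{3.6}$$

where $\Gamma$ is the free-fall parabola

$$\Gamma(t)=(t+2\tau_j)\big((2\alpha-\tfrac32)\tau_j-t\big).$$

## 4. The fixed-point problem

We use Seeley's extension theorem [15]: there is a linear extension operator $C([0,1])\to C_b(\mathbb R)$ that is bounded from $C^k([0,1])$ to $C_b^k(\mathbb R)$ for every $k\ge0$. Let $\operatorname{Ext}_m$ be its rescaling to $\mathsf C_m$. Its norm on $C^k$ is at most $C_k\delta_m^{-k}$.

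Let $\chi_m^-,\chi_m^+:\mathsf W_m\to[0,1]$ be rescalings of a fixed smooth cutoff. They are supported in the left and right layer respectively, and equal $1$ near the corresponding end.

The unknown is a pair

$$\big(P,(\alpha_m)_{m\ge N}\big)\in\mathcal X:=C\big([0,\infty)\times[s_N,0)\big)\times\prod_{m\ge N}[\tfrac12,1].$$

We use locally uniform convergence in the first factor and the product topology in the second. A map $\mathcal X\to\mathcal X$ is defined in five steps.

**Step 1: the truncated pressure.** For $t\in J_n$ with $n\ge N$, let $\tilde p(q,t)$ be the point nearest to $P(q,t)$ in the interval

$$\begin{cases}
[K^{-1}\Pi_n\langle r_n\rangle^{-5},\ K\Pi_n\langle r_n\rangle^{-3/2}] & \text{if }q<q_n,\\
[\varepsilon_m^{20}\Pi_m,\ \varepsilon_m^{-1}\Pi_m] & \text{if $q$ is in cell $m$, }N\le m\le n,\\
[d^2,\ 2\bar h^2+\Psi] & \text{if }q\ge q_*.
\end{cases} \tag{4.1}$$

On each core $\mathsf C_m$, let $p(q,t)$ be the point nearest to $\tilde p(q,t)$ within distance $\delta_m$ of $\tilde p(q_m,t)$. Elsewhere let $p=\tilde p$. Then $p$ still lies in the intervals (4.1).

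For the auxiliary times $t\in J_i$ with $N_0\le i<N$, put $p=\Pi_i\langle r_i\rangle^{-2}$. In cell $m$, the bounds (3.2) now hold for all $N_0\le i<m$.

**Step 2: chains.** For $q\in\mathsf C_m$, take the chain for $p(q,\cdot)$ with final data $(b(m),\alpha_m)$. Denote its parameters by $A_i(q)$.

For $q\in\mathsf W_m$, take the chain with final data $(j,\alpha(q))$, where $j=a(m)$ and

$$\alpha=1+\chi_m^-\Big(\operatorname{Ext}_m\big[A_j-\tfrac14\big]-\tfrac34\Big)+\chi_m^+\Big(\operatorname{Ext}_{m-1}\big[A_j-\tfrac14\big]-\tfrac34\Big). \tag{4.2}$$

The last term is omitted if $m=N$. On the two adjacent cores $A_j-\frac14=O(\varepsilon_j)$, so $\alpha\in[\frac18,1]$. In the bulk, $\alpha=1$.

If a chain ends before $s_N$, continue it to $s_N$ by (2.1).

**Step 3: the initial data.** Step 2 gives $(h,w)$ at time $s_N$ for $0<q<q_*$. Replace $h$ by $\Theta(h)$, where $\Theta\ge d$ is a fixed smooth function with $\Theta(h)=h$ for $h\ge2d$. Then, on $\mathsf W_N$, replace $(h,w)$ by $(1-\chi_N^+)(h,w)+\chi_N^+(d,0)$.

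For $q\ge q_*$ put $(h,w)=(\bar h,U\beta(y))$. Here $\beta\in C_c^\infty(0,1)$ is fixed with $\int\beta=1$, and $U$ is the point of $[-\tau_N^2,\tau_N^2]$ nearest to $-\int_0^{q_*}wv^2\,dq$.

**Step 4: the new pressure.** Solve (2.1) on $[s_N,0)$ with these data and the pressure $p$. Let $P^{\rm new}$ be the bounded solution of $LP^{\rm new}=f$ with $P_q^{\rm new}(0,t)=0$.

**Step 5: the landing times.** For $m\ge N$ let $j=b(m)$. Starting from the final state of the chain at $q_m$, solve

$$\gamma''=\frac{p(q_m,t)}{\max(\gamma,\tau_j|t|/10)^2}-2\qquad\text{on }[s_j,s_m].$$

Continue $\gamma$ to $t_m$ by $\gamma''=-2$, and set

$$\alpha_m^{\rm new}=\alpha_m-\frac{\gamma(t_m)}{4\tau_j^2}.$$

By (3.3), the integral of $\gamma''+2$ is $O(\varepsilon_m^2\tau_j)$. So (3.6) gives

$$\gamma'=\Gamma'+O(\varepsilon_m\tau_j)\ \text{ on }[s_j,t_m],\qquad \gamma(t_m)=\big(4\alpha_m-3+O(\varepsilon_m)\big)\tau_j^2. \tag{4.3}$$

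In particular $\alpha_m^{\rm new}=\frac34+O(\varepsilon_m)\in[\frac12,1]$.

**Lemma 2.** *All the trajectories above exist for $t<0$. If $q$ is in cell $m$, $t\in J_n$ and $i=\min(m,n)$, then*

$$\tfrac14\tau_i^{9/2}\le h\lesssim1,\qquad -1\le w\lesssim\tau_i^{-1/2}. \tag{4.4}$$

*The map $\mathcal X\to\mathcal X$ has a fixed point.*

*Proof.* The starting velocities are $O(\tau_{N_0})$ and $w_t\ge-2$, so $w\ge-1$.

Up to the time considered, $p\ge4\ell$, where $\ell=\frac14\tau_i^{9/2}$. While $\ell\le h\le2\ell$, we have $h_{tt}\ge2/(3\ell)$. A trajectory entering this range from above can therefore descend by at most $3\ell/4$. Since $h\ge2\ell$ at time $s_{N_0}$, and again after Step 3, the lower bound on $h$ follows.

While $w>0$ we have $(w^2/2)_t\le-pv_t$. Also $p\le\tau_l^{7/2}$ on $J_l$ for $l<m$, and $p\le\tau_m^{7/2}$ on $[s_m,0)$. Summing over these intervals gives

$$w^2\lesssim1+\sum_{l\le i}\tau_l^{7/2-9/2}\lesssim\tau_i^{-1}.$$

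Thus $|w|\lesssim|t|^{-1/2}$, and $h\lesssim1$. In the exterior the same argument gives $h\ge d^2/4$, and then (2.1) bounds $h$ and $w$.

On each compact time interval, $h,v,w,w_t$ are therefore bounded uniformly in $q$ and over $\mathcal X$. By the maximum principle, $P^{\rm new}$ is bounded and Lipschitz in $t$. By (2.2) it is Lipschitz in $q$. These bounds are uniform over $\mathcal X$, so the map has relatively compact range.

If the unknowns converge, then $p$ converges locally uniformly, and the chain parameters converge uniformly on each cell. The data and the trajectories converge pointwise and boundedly, and each $\alpha_m^{\rm new}$ converges. Every limit point of the new pressures solves the limiting elliptic problem, whose solution is unique. The map is thus continuous, and the Schauder–Tychonoff theorem applies. ∎

Fix such a fixed point from now on. Thus $LP=f$, while $h$ solves (2.1) with the truncated pressure $p$. We must prove that $p=P$.

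## 5. Cores and walls

Write $h_m(t)=h(q_m,t)$.

**Lemma 3.** *Let $m\ge N$ and $j=b(m)$.*

*(i) On $[s_j,s_m]$ we have $h_m\ge\tau_j|t|/10$ and $|\dot h_m|\lesssim\tau_j$. Moreover $\dot h_m(s_m)=-(1+O(\varepsilon_m))\tau_m\varepsilon_m^{-2}$, and the free-fall parabola tangent to $h_m$ at $s_m$ vanishes at $t_m$.*

*(ii) If $h_m\ge\tau_m^2\varepsilon_m^7$ on $[s_j,t]$, then on $\mathsf C_m\times[s_j,t]$,*

$$|h-h_m|+\tau_m|w-\dot h_m|\le\tau_m^{5/2}.$$

*Proof.* We argue first with $\Theta$ omitted from Step 3.

(i) At the fixed point, $\gamma(t_m)=0$ and $\alpha_m=\frac34+O(\varepsilon_m)$. By (4.3), $\gamma'=-2\tau_j-2t+O(\varepsilon_m\tau_j)$. For $s_j\le t\le s_m$ this gives

$$\gamma(t)=(t_m-t)\big(2\tau_j+t+O(\varepsilon_m\tau_j)\big)>\tau_j|t|/10 .$$

So $\gamma$ solves (2.1) on $[s_j,s_m]$ and equals $h_m$ there. This proves (i).

(ii) Fix $q\in\mathsf C_m$ and let $\Delta=h(q,\cdot)-h_m$. Step 1 gives $|p(q,t)-p(q_m,t)|\le\delta_m$. Hence the corresponding $\nu_i$ differ by at most $\tau_m$ in $L^1$. The Lipschitz dependence of chains gives $\Delta(s_j)=0$ and $|\dot\Delta(s_j)|\lesssim\tau_j\tau_m$.

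On $[s_j,0)$ we have $p\le\tau_m^4\varepsilon_m^{-11}$. As long as $|\Delta|\le\frac12\tau_m^2\varepsilon_m^7$, it follows that

$$|\ddot\Delta|\le\varepsilon_m^{-C}\big(\tau_m^{-2}|\Delta|+\tau_m\big).$$

The time interval has length at most $\tau_m\varepsilon_m^{-2}$. Gronwall's inequality gives $|\Delta|+\tau_m|\dot\Delta|\le\tau_m^3\exp(\varepsilon_m^{-C})$, and (2.4) proves (ii).

These bounds and (3.5) show that $h(q,s_N)\gtrsim\tau_N^2\gg d$ on every core. So $\Theta$ has no effect there. ∎

**Lemma 4.** *Let $t\in J_n$ with $n\ge N$. If $a(m)\le n$, then*

$$\int_{\mathsf W_m}v^4\lesssim\tau_m,\qquad \int_{\mathsf W_m}f\lesssim\tau_m^2. \tag{5.1}$$

*Furthermore,*

$$M_n\int_0^{q_n}v^4\lesssim\varepsilon_n^4,\qquad M_n\int_0^{q_n}f\lesssim\varepsilon_n^7\Pi_n. \tag{5.2}$$

*Finally, $\int_0^\infty wv^2\,dq=0$ at time $s_N$.*

*Proof.* Let $j=a(m)$. In the bulk of $\mathsf W_m$ we have $\alpha=1$, so $\Gamma\ge\tau_j^2$ on $[s_j,0]$. By (3.6) and $h_{tt}\ge-2$, we get $h\ge\frac12\tau_j^2$ on $[s_j,0)$. In particular, $\Theta$ has no effect in the bulk.

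By (3.3) and (4.1), $\int_{s_j}^0p\,dt\lesssim\tau_j^5$, so $|w|\lesssim\tau_j$. Thus in the bulk

$$v\lesssim\tau_m^{-1/2},\qquad |w|\lesssim\tau_m^{1/4}.$$

In the layers, (4.4) bounds $v^4$, $f$ and $|w|v^2$ by $C\tau_m^{-18}$. Their total length is $2\tau_m^{20}$. This proves (5.1), and also $\int_{\mathsf W_m}|w|v^2\lesssim\tau_m^{9/4}$.

The rest of $(0,q_n)$ consists of the cores with $m>n$ and the walls with $a(m)>n$. Its measure is $O(\delta_n)$. By (3.5) and Lemma 3, on this set

$$v\lesssim\tau_n^{-2}\varepsilon_n^{-1},\qquad |w|v\lesssim\tau_n^{-1}\varepsilon_n^{-1}. \tag{5.3}$$

It contributes $O(\tau_n^{-3}\varepsilon_n^4)$ to $\int v^4$ and $O(\tau_n\varepsilon_n^5)$ to $\int f$. Adding (5.1) for the other walls gives (5.2).

At time $s_N$, the bounds (5.3) also hold on $\mathsf C_N$. Hence

$$\int_0^{q_*}|w|v^2\lesssim\tau_N^2\varepsilon_N^6+\tau_N^{9/4}\ll\tau_N^2 .$$

So $U=-\int_0^{q_*}wv^2$, which is the last assertion. ∎

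## 6. The pressure

Define

$$Z_m=\frac{h_m}{\tau_m^2\varepsilon_m^2},\qquad X_m=\frac{\delta_m}{h_m},\qquad \mathcal P_m=\frac{P(q_m,t)}{\Pi_m},\qquad \mathcal D_m=\frac{M_mP_q(q_m,t)}{\Pi_m}.$$

A prime on $Z_m$ denotes $d/dr_m$. Also put

$$F_m=2Z_m'^2Z_m^{-3}+2\varepsilon_m^6Z_m^{-2},\qquad \mathcal E(t)=\sup_{q\ge q_*}\frac{|h-\bar h|+\tau_N|w|}{d\,\omega}.$$

Our bootstrap hypothesis at a time $t\in J_n$ is

$$\begin{aligned}
&\mathcal E\le\tau_N^{1/2},\\
&\varepsilon_m^5\le Z_m\le\varepsilon_m^{-5},\quad Z_m'^2(1+Z_m^{-4})\le4 &&(N\le m\le n),\\
&Z_m\le\varepsilon_m^2 &&(N\le m<n).
\end{aligned} \tag{6.1}$$

**Lemma 5.** *Suppose that (6.1) holds on $[s_N,t]$, with $t\in J_n$. Then the following hold at time $t$.*

*(i) We have $p=P$ for $q\ge q_n$, and $|P_q|\le1$ on $[0,q_*]$. In the exterior,*

$$|P-2\bar h^2|\lesssim(\mathcal E+\tau_N\varepsilon_N^{-2})\Psi .$$

*(ii) On $[0,q_n]$ we have $\frac12\mathcal P_n\le P/\Pi_n\le\mathcal P_n+C\varepsilon_n^7$. Moreover,*

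$$(1+Z_n^{-4})\mathcal P_n=F_n+\rho,\qquad -C\varepsilon_n^4\mathcal P_n-C\tau_n^{1/4}\le\rho\le C\varepsilon_n^7. \tag{6.2}$$

*(iii) For $N\le m\le n-2$ we have $|\ddot X_m|\lesssim\varepsilon_m^8\Pi_m/M_m$. If $n>N$, then*

$$|\ddot X_{n-1}+\ddot X_n|\lesssim(\varepsilon_n^7+\varepsilon_n^4\mathcal P_n)\,\Pi_n/M_n .$$

*Proof.* Let $S=1+\max_{N-1\le m\le n}\mathcal P_m$ and $\lambda_m=\Pi_{m-1}/\Pi_m\in\{4,16\}$.

*The inner region.* We have $P_q(0)=0$, $P_{qq}\ge-f$ and $(P_q/P)_q\le v^4$. By (5.2), on $[0,q_n]$,

$$-C\varepsilon_n^7\Pi_n\le M_nP_q\le C\varepsilon_n^4P. \tag{6.3}$$

This gives the first assertion of (ii), and

$$-C\varepsilon_n^7\le\mathcal D_n\le C\varepsilon_n^4\mathcal P_n. \tag{6.4}$$

*Cell $m$, for $N\le m\le n$.* By (6.1), $Z_m^{-4}+F_m\le\varepsilon_m^{-C}$. By Lemma 3(ii),

$$M_m\int_{\mathsf C_m}v^4=Z_m^{-4}+O(\tau_m^{1/3}),\qquad \frac{M_m}{\Pi_m}\int_{\mathsf C_m}f=F_m+O(\tau_m^{1/3}). \tag{6.5}$$

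The Dirichlet Green function of $-\partial_q^2$ on the cell, with source at $q$, is at most $q-q_m$. Since $P_{qq}\ge-f$, the function $P$ exceeds its chord by at most $\int(q-q_m)f\lesssim\tau_m\Pi_m$. Hence $P\lesssim S\Pi_m$ on the cell.

Now (2.2), (5.1) and (6.5) give

$$\begin{gathered}
|P_q|\le\varepsilon_m^{-C}S\,\frac{\Pi_m}{M_m},\qquad \int_{\mathsf W_m}|P_{qq}|\lesssim\tau_mS\,\frac{\Pi_m}{M_m},\\
\int_{q_m}^{q_{m-1}}(q-q_m)|P_{qq}|\lesssim\tau_mS\,\Pi_m .
\end{gathered} \tag{6.6}$$

Thus $P$ differs from its chord by $O(\tau_mS\Pi_m)$. Its oscillation on the core obeys the same bound. The last estimate in (6.6) also compares $P_q(q_{m-1})$ with the slope of the chord:

$$\frac{M_m}{\Pi_m}P_q(q_{m-1})=\lambda_m\mathcal P_{m-1}-\mathcal P_m+O(\tau_mS). \tag{6.7}$$

Integrating (2.2) over the cell gives

$$\frac{M_m}{\Pi_m}P_q(q_{m-1})-\mathcal D_m=Z_m^{-4}\mathcal P_m-F_m+O(\tau_m^{1/4}S). \tag{6.8}$$

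Therefore

$$(1+Z_m^{-4})\mathcal P_m=F_m+\lambda_m\mathcal P_{m-1}-\mathcal D_m+O(\tau_m^{1/4}S). \tag{6.9}$$

For $N-1\le m<n$, equation (6.7) in cell $m+1$ shows that

$$-CS\le\mathcal D_m\le C\mathcal P_m+C\tau_mS. \tag{6.10}$$

*The exterior.* Since $d\omega^2\le\hat h$ and $d\le\tau_N^2$, we have $|h-\bar h|\le\mathcal E\bar h$ and $w^2\le\mathcal E\bar h$. Conditions (E1) and (E2) then give $L\Psi\ge\frac12v^4\Psi$, and

$$\big|L(P-2\bar h^2)\big|=\big|2v^4(w^2h+h^2-\bar h^2)+2(\bar h^2)_{qq}\big|\lesssim(\mathcal E+\tau_N)v^4\Psi .$$

By (6.7), $|P_q(q_*)|\lesssim S\tau_N\varepsilon_N^{-2}$. Fix a smooth $\psi$ supported in $[0,1)$ with $\psi'(0)=1$. The function

$$P-2\bar h^2-P_q(q_*)\,d^2\psi(y)$$

has zero derivative at $q_*$, as does $\Psi$. Also $|L(d^2\psi(y))|\lesssim v^4\Psi$. The maximum principle gives

$$|P-2\bar h^2|\lesssim(\mathcal E+S\tau_N\varepsilon_N^{-2})\Psi. \tag{6.11}$$

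In particular $\mathcal P_{N-1}\lesssim\varepsilon_N^{14}S$.

*Conclusion.* By (6.1),

$$\frac{F_m}{1+Z_m^{-4}}\le\frac{8Z_m^5}{(1+Z_m^4)^2}+\frac{2\varepsilon_m^6Z_m^2}{1+Z_m^4}.$$

This is $O(1)$ for $m=n$ and $O(\varepsilon_m^{10})$ for $m<n$. Equations (6.4), (6.9) and (6.10) give $\mathcal P_m\lesssim\varepsilon_m^8S$ for $m<n$, and then $\mathcal P_n\lesssim1+\varepsilon_n^8S$. Hence

$$S\lesssim1,\qquad \mathcal P_m\lesssim\varepsilon_m^8\quad(N-1\le m<n). \tag{6.12}$$

Now (6.2) follows from (6.4) and (6.9).

Inserting the upper bounds on $\mathcal D_m$ into (6.9) gives, for $N\le m\le n$,

$$\mathcal P_m\gtrsim\frac{\varepsilon_m^6}{Z_m^2+Z_m^{-2}}\gtrsim\varepsilon_m^{16}.$$

By (6.11), $P(q_*)\ge d^2$. Comparing with chords, we get $\varepsilon_m^{16}\Pi_m\lesssim P\lesssim\Pi_m$ on each cell $m\le n$. In the exterior $f\ge d^2v^4$, so $P\ge d^2$ by the maximum principle. Also $P\le2\bar h^2+\Psi$ there, by (6.11).

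So $P$ lies in the intervals (4.1) for $q\ge q_n$. By (6.3) and (6.6), $|P_q|\le1$ on $[0,q_*]$, so the further truncation on the cores $m\le n$ is inactive. This proves (i).

Since $p=P$ at $q_m$ for $m\le n$, equations (2.1) and (6.8) give

$$\ddot X_m=\frac{\Pi_m}{M_m}\big(F_m-Z_m^{-4}\mathcal P_m\big)=P_q(q_m)-P_q(q_{m-1})+O\Big(\tau_m^{1/4}\frac{\Pi_m}{M_m}\Big).$$

By (6.7) and (6.12), $|\mathcal D_m|\lesssim\varepsilon_m^8$ for $N-1\le m\le n-2$. Together with (6.4), this proves (iii). ∎

## 7. Removing the truncation

**Proposition 6.** *For a suitable absolute constant $K$ and all large $N$, the bounds (6.1) hold on $[s_N,0)$, and $p=P$ everywhere.*

*Proof.* At $s_N$, the bounds (6.1) hold strictly, by Lemma 3(i) and because $\mathcal E(s_N)\lesssim\tau_N\varepsilon_N^{-6}$. Suppose that they hold on $[s_N,t^*)$, with $t^*<0$. We improve each of them on this interval. Below, $C_0$ denotes absolute constants, which do not depend on $K$.

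*The exterior.* Lemma 5(i) gives $|h_{tt}|\lesssim(\mathcal E+\tau_N\varepsilon_N^{-2})\omega$. Hence

$$\mathcal E(t)\le\mathcal E(s_N)+C\tau_N^{-1}\varepsilon_N^{-6}\int_{s_N}^t\big(\mathcal E+\tau_N\varepsilon_N^{-2}\big)\,dt' .$$

By Gronwall's inequality and (2.4), $\mathcal E\le\tau_N\exp(\varepsilon_N^{-7})\le\frac12\tau_N^{1/2}$.

*Core $n$ during $J_n$.* Drop the index $n$. The variable $r$ lies in $[-\frac12\varepsilon^{-4},\frac14\varepsilon^{-4})$. Equations (2.1) and (6.2) become

$$Z''=\mathcal PZ^{-2}-2\varepsilon^6,\qquad (1/Z)''=\mathcal P-\rho. \tag{7.1}$$

By (6.1), $|(1/Z)'|\le2$. Since $\rho\le C\varepsilon^7$, the second equation gives $\int\mathcal P\,dr\lesssim1$. Then (6.2) gives $\int|\rho|\,dr\lesssim\varepsilon^3$.

From (7.1),

$$\big(Z'^2(1+Z^{-4})+4\varepsilon^6Z\big)'=-2\rho\,(1/Z)' .$$

At time $s_n$, Lemma 3(i) gives $Z'=-1+O(\varepsilon)$ and $Z\asymp\varepsilon^{-4}$. Also $\varepsilon^6Z\le\varepsilon$ throughout. So $Z'$ never vanishes, and

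$$Z'=-\frac{1+O(\varepsilon)}{\sqrt{1+Z^{-4}}},\qquad (1/Z)'=\frac{1+O(\varepsilon)}{\sqrt{1+Z^4}}. \tag{7.2}$$

We next locate the pulse in time. Let $Z_b$ be the free-fall parabola of Lemma 3(i), in the present variables. It satisfies $Z_b=-(1+O(\varepsilon))r$.

For $r\le-1$ we have $Z\ge Z_b\ge|r|/2$. Since $C\varepsilon^7\le\langle r\rangle^{-3/2}$ on $J_n$, equation (6.2) gives $\mathcal P\le C_0|r|^{-3/2}$. Therefore $0\le(Z-Z_b)''\le C_0|r|^{-7/2}$. Integrating twice gives $0\le Z-Z_b\le C_0$ for $r\le-1$.

For $r\ge-1$ we use $-\frac32\le(Z-1/Z)'\le-\frac12$, which follows from (7.2). Altogether,

$$C_0^{-1}\le\frac Z{\langle r\rangle}\le C_0\quad(r\le0),\qquad C_0^{-1}\le Z\langle r\rangle\le C_0\quad(r\ge0). \tag{7.3}$$

Equations (7.2) and (7.3) strictly improve the bounds on $Z_n$ in (6.1). At time $s_{n+1}$ they give $Z_n\asymp\varepsilon_n^4$ and $(1/Z_n)'=1+O(\varepsilon_n)$.

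*Core $m$ after $s_{m+1}$.* We have $\dot X_m=V_m(1/Z_m)'$, where

$$V_m=\tau_m^2\varepsilon_m^2=\tau_m\varepsilon_m^4\,\Pi_m/M_m .$$

On $J_{m+1}$, equation (7.2) gives $0\le\dot X_{m+1}\le V_m/3$. By Lemma 5(iii) and $\int\mathcal P_{m+1}\,dr_{m+1}\lesssim1$, the sum $\dot X_m+\dot X_{m+1}$ changes by $O(\varepsilon_m^3V_m)$ on this interval. After $s_{m+2}$, the same lemma shows that $\dot X_m$ changes by $O(\varepsilon_m^4V_m)$.

Hence $\frac12\le(1/Z_m)'\le\frac32$ for $t\ge s_{m+1}$. Since $r_m<\varepsilon_m^{-4}$ for $t<0$, we obtain

$$Z_m\asymp\varepsilon_m^4,\qquad Z_m'^2(1+Z_m^{-4})\le3 .$$

All the bounds in (6.1) are now strictly improved. The conditions that first apply at a time $s_n$ hold strictly there, by Lemma 3(i) and (7.3). Only finitely many conditions are involved near $t^*$. By continuity, (6.1) holds on $[s_N,0)$.

*The inner truncation.* By (7.2),

$$\frac{F}{1+Z^{-4}}=\frac{(2+O(\varepsilon))Z^5}{(1+Z^4)^2}+\frac{2\varepsilon^6Z^2}{1+Z^4}.$$

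By (7.3), this lies between $C_0^{-1}\langle r\rangle^{-5}$ and $C_0\langle r\rangle^{-2}$. For $N$ large, Lemma 5(ii) gives

$$C_0^{-1}\langle r_n\rangle^{-5}\le P/\Pi_n\le C_0\langle r_n\rangle^{-3/2}\qquad\text{on }[0,q_n]\times J_n,$$

with a larger absolute constant $C_0$. Choose $K$ greater than this constant. Then $\tilde p=P$ everywhere. Since $|P_q|\le1$ on all cores, $p=P$. ∎

We have now constructed an exact solution of (2.1)–(2.2) on $[s_N,0)$.

## 8. Smoothness

From here on, constants may depend on $N$ and on the exterior profile.

**Proposition 7.** *The even extensions of $h(\cdot,s_N)$ and $w(\cdot,s_N)$ belong to $C^\infty(\mathbb R)$.*

*Proof.* Call each of the pairs

$$(\mathsf C_m,\ b(m)),\qquad (\mathsf C_m\cup\mathsf W_m\cup\mathsf C_{m-1},\ a(m))$$

a *patch* $(Q,j)$, omitting $\mathsf C_{N-1}$. By the restriction property in Section 3, the trajectory of every $q\in Q$ is, up to time $s_j$, a chain with final index $j$. If $j>N$, Step 3 does not alter it.

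**Claim.** *For every $k$ there are $\Lambda_k,c_k$ such that, on every patch, the maps*

$$q\mapsto A_i\quad(i\le j),\qquad q\mapsto p\in L^\infty(J_i),\quad q\mapsto h\in C^1(\overline{J_i})\quad(i<j)$$

*are $C^k$, with derivatives of order at most $k$ bounded by $\Lambda_k\tau_i^{-c_k}$.*

The case $k=0$ follows from the construction and the continuity of $P$. Assume the claim for $k-1$.

We first treat $p$. For $i<N$ it does not depend on $q$. For $i\ge N$, the case $k=1$ follows from $|P_q|\le1$ and the boundedness of $P_{qq}$ on $J_i$. For $k\ge2$, differentiate $p_{qq}=v^4p-f$ a total of $k-2$ times, and use $v\le\tau_i^{-3}$ from (3.5).

Next suppose that the final value $A_j$ is $C^k$ on the patch, with derivatives bounded by a constant times a power of $\tau_j^{-1}$, uniformly over patches. Then all the $A_i$ are $C^k$. Put $\xi_i=|\partial_q^kA_i|$. Differentiating (3.4) gives

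$$\xi_i\le C_1\varepsilon_i(\xi_{i-1}+\xi_i+\xi_{i+1})+\Lambda\tau_i^{-c}\qquad(N_0<i<j), \tag{8.1}$$

with $\xi_{N_0}=0$ and $\xi_j\le\Lambda\tau_j^{-c}$. Here $\Lambda$ and $c$ depend on $k$ but not on the patch. The constant $C_1$ involves only first derivatives of $E_i$, so it is independent of both $k$ and $N$. We may thus assume that $3C_1\varepsilon_{N_0}\le\frac12$.

Since $\varepsilon_i\to0$, there is an $i_0$ such that $(2+2^c)C_1\varepsilon_i\le\frac12$ for $i\ge i_0$. With the weight $\Omega_i=\tau_{\max(i,i_0)}^{-c}$, inequality (8.1) yields

$$\sup_i\frac{\xi_i}{\Omega_i}\le\frac12\sup_i\frac{\xi_i}{\Omega_i}+\Lambda. \tag{8.2}$$

This is the required bound on $A_i$, uniformly in $j$.

The assumption on $A_j$ holds on core patches, where $A_j$ is constant. So the bound is proved on all cores. On a wall patch, $A_j$ is given by (4.2) on the wall, and it coincides with the Seeley extension near each adjacent core. It is therefore $C^k$ across the interfaces. The extensions and cutoffs cost powers of $\delta_m^{-1}$ and $\tau_m^{-20}$. These are bounded by powers of $\tau_j^{-1}$, because $m\le4j+3$. So the assumption holds on wall patches too.

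Lemma 1 now gives the bound on $h$, which proves the claim.

Taking $i=N$ in the claim bounds every derivative of the initial data, uniformly over the patches with $j>N$. There are only finitely many other patches. On these, the data are obtained from a smooth state at time $s_j$ by the flow of (2.1) with a pressure independent of $q$, followed by Step 3. Near $q_*$ the data equal $(d,0)$. So the data are smooth on $(0,\infty)$ with bounded derivatives, and they extend smoothly to $[0,\infty)$.

It remains to show that their odd derivatives vanish at $0$. By the claim, each of $A_i$, $p|_{J_i}$ and $h|_{J_i}$ extends smoothly to $q=0$. Let $k$ be odd, and suppose that their odd derivatives of order less than $k$ vanish there.

Then $\partial_q^kp=0$ at $q=0$. This is the boundary condition if $k=1$, and it follows from (2.2) if $k\ge3$. In the $k$-th derivative of (3.4), every term contains a $q$-derivative of odd order. So at $q=0$, inequality (8.1) holds for all $i>N_0$ with $\Lambda=0$. With $c=c_k$, the supremum in (8.2) is finite by the claim, and it must therefore be zero. Lemma 1 then gives $\partial_q^kh=\partial_q^kw=0$ at $q=0$. This completes the induction. ∎

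## 9. Proof of the theorem

**Regularity before the blow-up time.** Extend the solution evenly in $q$, and fix a compact interval $[s_N,t']$ with $t'<0$. There $h,v,w$ are bounded and $p$ is bounded in $C_b^1$.

If $p$ is bounded in $C_b^k$, then (2.1) and Proposition 7 bound $(h,w)$ in $C_b^k$. Equation (2.2) then bounds $p$ in $C_b^{k+2}$. So all $q$-derivatives are bounded. Since $p=L^{-1}f$ depends smoothly on $(h,w)\in C_b^k$, the solution is also smooth in time.

Write $h_\infty=\bar h(\infty)$ for now, and let $\Delta=|h-h_\infty|+|w|$. Choose $\theta>0$ with $v^4\ge4\theta^2$. Since $|L(p-2h_\infty^2)|\le C\Delta$, comparison gives

$$|p-2h_\infty^2|\le C\,e^{-2\theta|\cdot|}*\Delta .$$

Initially $\Delta$ has compact support. Gronwall's inequality bounds $\sup_q\min(e^{\theta|q|},R)\Delta$ uniformly in $R$. So $\Delta$ decays exponentially. By interpolation, so do all derivatives of $h$.

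By (2.3) and the last assertion of Lemma 4, $u(\cdot,s_N)$ has compact support. Since $u_t=-p_q$ and $p=h^2(2+h_{tt})$, the function $u$ and its derivatives also decay exponentially.

Thus (2.3) defines a solution of SGN with $(h-h_\infty,u)\in C^\infty([s_N,0);H^s)$ for all $s$. Its data are a $C_c^\infty$ perturbation of still water, and $h(\cdot,s_N)\ge d$. By uniqueness, it is the solution given by the local theory.

**Blow-up.** The depth is bounded up to $t=0$, by Lemma 2. We have $|p_q|\le1$ on $[0,q_*]$. In the exterior, $p$ and $p_{qq}$ are bounded, so $p_q$ is bounded there too. Hence $u$ is bounded.

For each $n\ge N$, the estimate (3.5) holds on $J_n$ for all small $q>0$. By continuity,

$$h(0,t)\asymp\tau_n^2\varepsilon_n+\tau_n|t-t_n|\qquad(t\in J_n),$$

with constants independent of $n$. Thus $h(0,t)\le Ct^2$.

For a fixed large $C$, the function $\log h(0,t)$ decreases by at least $1$ over $[t_n-C\varepsilon_n\tau_n,\,t_n]$. It increases by at least $1$ over $[t_n,\,t_n+C\varepsilon_n\tau_n]$. At the origin $u_x=-\partial_t\log h$. So in each $J_n$ with $n$ large, $|t|u_x(0,t)$ takes values of both signs with modulus at least $c/\varepsilon_n$. This proves (1.2), and shows that the solution cannot be continued.

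**Part (a).** The equations are invariant under time translation and under

$$(h,u)(x,t)\mapsto(\lambda h,\lambda^{1/2}u)(x/\lambda,\ t/\lambda^{1/2}). \tag{9.1}$$

Take $\bar h=\hat h\equiv d$, and rescale $d$ to the prescribed $h_\infty$. Step 3 ensures that $h_0\ge h_\infty$.

**Part (b).** Keep $N$ fixed, and let $R$ and $D$ be large. Let $\hat h$ increase from $d$ to $D$ and then stay constant. Take $\hat h^2$ affine with slope $c\tau_N$ in between, with its two corners rounded on the scales $d^2$ and $D^2$. For a small absolute $c$, the inequality in (E1) holds for $\hat h$.

Let $q^\sharp$ be the point where $\hat h$ reaches $D$. Put $\bar h=\hat h$ for $q\le q^\sharp$, and

$$\bar h=D\,\phi\big((q-q^\sharp)/D^2\big)\qquad\text{for }q\ge q^\sharp .$$

Here $\phi$ is smooth and nondecreasing, equal to $1$ near $0$ and to $R$ on $[1,\infty)$. For $q>q^\sharp$, condition (E2) reduces to $C_R\le\tau_N(D/d)^{1/4}$. This holds when $D$ is large in terms of $R$.

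The resulting data satisfy $h_0\le RD$. They equal $(RD,0)$ outside $|x|\le C_ND$, and their kinetic energy is at most $C_N$. The constant $C_N$ does not depend on $R$ or $D$.

Apply (9.1) with $\lambda=h_\infty/(RD)$. The support then has length $O(1/R)$, and $0<h_0\le h_\infty$, so the potential energy is $O(1/R)$. The kinetic energy is $O(\lambda^3)$ and the lifespan is $O(\lambda^{1/2})$. Taking $R$ large proves (b).

**Periodic solutions.** Take $\bar h=\hat h\equiv d$, replace $[0,\infty)$ by $[0,1]$, and impose $P_q(1,t)=0$. The exterior comparison functions in Lemma 5 are constant near $q=1$, so Sections 4–8 apply unchanged. The data are also constant near $q=1$, so their even $2$-periodic extension is smooth, and regularity propagates as above.

By Lemma 4 and $u_t=-p_q$, we have $u(1,t)=0$. The Eulerian period $2\int_0^1v\,dq$ is therefore constant in time, and (9.1) gives it any prescribed value. ∎
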